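\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\supp}{supp}

\title{The Dirichlet spectrum determines a quadrilateral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two plane quadrilaterals with the same Dirichlet spectrum are congruent. No convexity, symmetry or genericity is assumed. The main step is a calculation, to all orders, of the wave trace singularity produced by the shortest closed diffractive trajectories. This extends to four sides the theorem of Durso on triangles, and it contains the known Dirichlet results on parallelograms and trapezoids.
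\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The subject of this paper is Kac's inverse spectral problem \cite{Kac} for polygons with four sides. By a \emph{quadrilateral} we mean the open region $P\subset\R^2$ bounded by a simple closed polygon with four vertices, none of whose interior angles equals $\pi$. It need not be convex. We write $\lambda_1^2<\lambda_2^2\le\cdots$ for the eigenvalues of the nonnegative Dirichlet Laplacian $\Delta$ on $P$.

\begin{maintheorem}
Two quadrilaterals with the same Dirichlet eigenvalues, counted with multiplicity, are congruent.
\end{maintheorem}

Some restriction on the class of polygons is necessary, since Gordon, Webb and Wolpert \cite{GWW} constructed noncongruent isospectral polygons. Whether convex examples exist is a longstanding question; see \cite{CK} for a recent account. Durso \cite{Dur} proved that the spectrum determines a triangle among triangles, by combining heat invariants with the first singularity of the wave trace. Grieser and Maronna \cite{GM} later showed that the heat invariants suffice. These invariants come from the expansion
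\[
\sum_j e^{-t\lambda_j^2}=\frac{|P|}{4\pi t}-\frac{|\del P|}{8\sqrt{\pi t}}+\sum_\alpha\frac{\pi^2-\alpha^2}{24\pi\alpha}+O(e^{-c/t}),\qquad t\downarrow0,
\]
where $\alpha$ runs over the interior angles \cite{vdBS}. For a quadrilateral they amount to the three numbers
\begin{equation}\label{eq:heat}
|P|,\qquad|\del P|,\qquad\Sigma(P)=\sum_\alpha\frac1\alpha .
\end{equation}
Quadrilaterals depend on five parameters, and the earlier results concern special families with fewer. Lu and Rowlett \cite{LR} treated parallelograms and acute trapezoids. Hezari, Lu and Rowlett \cite{HLR1,HLR2} treated non-obtuse trapezoids, with Neumann and with Dirichlet conditions. In these theorems both domains are taken from the family in question. Enciso and G\'omez-Serrano \cite{EG} allow a larger class of competitors, but the polygon must be semi-regular.

Further invariants come from the wave trace, whose singularities lie at the lengths of closed billiard trajectories, including those diffracted at the vertices. The leading term at a diffractive trajectory was found by Hillairet \cite{Hil} on flat surfaces, and by Ford and Wunsch \cite{FW} on conic manifolds; see also \cite{FHH}. A length and a leading coefficient bring the number of invariants to five. That alone does not give uniqueness, because the equations are transcendental and several trajectories may have the same length. We therefore use the \emph{complete} expansion at one length, as Zelditch \cite{Zel} did with a bouncing ball orbit of an analytic domain.

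Let $r$ be the least distance within $\overline P$ between two opposite sides. The first positive singularity of the wave trace is at $t=2r$. Unless $r$ is the height of a trapezoid, we express this singularity by explicit integrals of the functions
\[
g_\alpha(u)=\frac{\nu\sin\pi\nu}{\cos\pi\nu-\cos2\nu u},\qquad\nu=\frac\pi\alpha,
\]
attached to the diffracting vertices. The expansion determines certain analytic functions, and their continuation reveals the individual angles. In this way we recover one side of $P$ and the two angles at its ends. The invariants \eqref{eq:heat} leave two positions for the fourth side. One is a polarization of the other, so the first eigenvalue tells them apart. This last step uses the Dirichlet condition, and we make no claim about the Neumann spectrum.

Section~\ref{sec:geom} classifies the shortest closed trajectories, and Section~\ref{sec:cone} writes the wave diffracted by one vertex as a superposition of plane waves. In Section~\ref{sec:loc} a commutator moves the trace away from the vertices. The trace formula is stated in Section~\ref{sec:trace} and proved in Section~\ref{sec:traceproof}. Sections~\ref{sec:angles} and~\ref{sec:fourth} recover the angles and the fourth side, and Section~\ref{sec:main} completes the proof. Two calculus lemmas are placed in Appendix~\ref{app}.

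\subsection*{Notation}
We put $e(\phi)=(\cos\phi,\sin\phi)$ and write $z=(x,y)$ for points of the plane. The letter $\psi$ stands for a smooth cutoff, even in each variable, equal to $1$ near the origin and with small support; it may change from line to line. In a quadrilateral $ABCD$ the same letter denotes a vertex and the interior angle there. For functions of $\lambda$, the sign $\equiv$ means equality modulo $O(\lambda^{-\infty})$ as $\lambda\to+\infty$.

\section{Geometry of quadrilaterals}\label{sec:geom}

\subsection{Shortest crossings}
Sides are always understood to be closed segments.

\begin{definition}
A \emph{crossing} of $P$ is a path in $\overline P$ joining two opposite sides. We write $r=r(P)>0$ for the least length of a crossing, the minimum being taken over both pairs of opposite sides. A crossing of length $r$ is \emph{shortest}.
\end{definition}

\begin{lemma}\label{lem:cross}
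Every shortest crossing $\gamma$ is a segment. If one of its endpoints is a vertex, then there is a side $b$, with angles $\alpha\ge\omega$ at its endpoints $p$ and $w$, for which one of the following holds.
\begin{enumerate}
\item[(S)] $\omega>\pi/2$ and $\gamma=b$.
\item[(H)] $\omega\le\pi/2$, $\alpha+\omega>\pi$, and $\gamma$ is the perpendicular from $p$ to the other side through $w$. Thus $r=|b|\sin\omega$, and $\gamma$ makes the angle $\theta=\pi/2-\omega$ with $b$.
\item[(B)] The same as \textup{(H)}, but with $\alpha+\omega=\pi$.
\end{enumerate}
The remaining shortest crossings sweep out at most two rectangles between parallel sides, which we call \emph{bands}. The edges of the bands are exactly the crossings of type \textup{(B)}.

There are at most two crossings of types \textup{(S)} and \textup{(H)} together. If there are two, their sides $b$ are adjacent.
\end{lemma}

\begin{proof}
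Let $\gamma$ join $p\in a$ to $q\in a'$, where $a$ and $a'$ are opposite. By minimality it meets $a\cup a'$ only at its endpoints. Every vertex lies in $a\cup a'$, so $\gamma$ cannot bend, and it is a segment. At an endpoint interior to a side, $\gamma$ is perpendicular to that side. If $p$ is a vertex, the interior angle between $\gamma$ and $a$ is at least $\pi/2$, since otherwise $\gamma$ could be shortened near $p$.

A diagonal is a crossing for both pairs of opposite sides. If it were shortest, the angles of $P$ at both its ends would therefore be at least $\pi$, which is impossible.

Now let $p$ be a vertex, and let $b=[p,w]$ be the side at $p$ other than $a$. Then either $q=w$ or $q$ is interior to $a'$. In the first case $\gamma=b$ and both angles of $b$ are at least $\pi/2$; we label the endpoints so that $\alpha\ge\omega$. In the second case $\gamma$ cuts the right triangle $pwq$ off $P$. Hence $\omega<\pi/2$, and the inequality $\alpha-\theta\ge\pi/2$ says that $\alpha+\omega\ge\pi$. This gives the three types.

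If neither endpoint is a vertex, then $a$ and $a'$ are parallel, and $\gamma$ may be translated in both directions until it reaches a vertex. The two limiting crossings have $\alpha+\omega=\pi$. Conversely, a crossing of type (B) is perpendicular to $a$ and $a'$ and may be translated along $a$, so it bounds a band of positive width.

Finally, a crossing of type (S) or (H) is determined by its side $b$. The angle sums $\alpha+\omega$ of two opposite sides add up to $2\pi$, so at most one of them exceeds $\pi$.
\end{proof}

Note that a crossing of type (H) satisfies
\begin{equation}\label{eq:theta}
0\le\theta<\frac\pi2<\alpha-\theta .
\end{equation}

\subsection{Closed trajectories}
A \emph{trajectory} is a unit speed path in $\overline P$ which is straight except for specular reflections at the sides and arbitrary changes of direction at the vertices. It may run along a side.

\begin{lemma}\label{lem:closed}
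Every closed trajectory has length at least $2r$. One of length $2r$ runs back and forth along a shortest crossing.
\end{lemma}

\begin{proof}
Suppose a closed trajectory $z(t)$ meets no two opposite sides. Then all the sides it meets contain a common vertex $v$, and it meets no other vertex. The function $|z(t)-v|^2$ is $C^1$ at reflections in those sides and at passages through $v$. Elsewhere its second derivative is $2$, so it cannot be periodic.

Hence the trajectory contains points $p$ and $q$ on opposite sides. They divide it into two crossings. If the total length is $2r$, both are shortest, and both equal $[p,q]$.
\end{proof}

\section{Single diffraction on a flat cone}\label{sec:cone}

In this section $\alpha\in(\pi/2,2\pi)\setminus\{\pi\}$ and $\nu=\pi/\alpha$, so that $\sin\pi\nu\ne0$. We set
\[
S_\alpha(\phi)=\frac{\nu\sin\pi\nu}{\cos\pi\nu-\cos\nu\phi},\qquad g_\alpha(u)=S_\alpha(2u).
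\]

\begin{lemma}\label{lem:g}
The even meromorphic functions $g_\alpha$ have the following properties.
\begin{enumerate}[(a)]
\item If $\alpha<\pi$, the only pole of $g_\alpha$ in $[0,\pi/2)$ is $\alpha-\pi/2$. It is simple, with residue $-1/2$. If $\alpha>\pi$, there is no pole in this interval.
\item $g_\alpha$ is injective on $[0,\alpha/2]$.
\item The constant $1$ and the functions $g_\alpha$, for distinct $\alpha$, are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
The poles are the points $\pm\pi/2+\alpha\mathbb Z$, and the derivative of the denominator at $\alpha-\pi/2$ is $-2\nu\sin\pi\nu$. This proves (a). Part (b) holds because the cosine is injective on $[0,\pi]$. For (c), the functions $g_\alpha(is)\sim-2\nu\sin(\pi\nu)e^{-2\nu s}$ decay at distinct rates as $s\to+\infty$.
\end{proof}

Let $C$ be the flat cone of angle $2\alpha$, with its Friedrichs Laplacian $\Delta_C$. Let $z,z'\in C$ have distances $\rho,\rho'$ from the tip and angular difference $\vartheta$, which is not $\pm\pi$ modulo $2\alpha$. Suppose $f$ is an even Schwartz function and $F(|z-z'|)$ is the kernel of $f(\sqrt\Delta)$ on $\R^2$. The Sommerfeld--Carslaw formula \cite{Car,CT} states that
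\begin{equation}\label{eq:SC}
f(\sqrt{\Delta_C})(z,z')=\sum_{|\vartheta+2k\alpha|<\pi}F(d_k)+\frac1{2\pi}\int_\R S_\alpha(\vartheta+is)\,F(R(s))\,ds,
\end{equation}
where
\[
d_k^2=\rho^2+\rho'^2-2\rho\rho'\cos(\vartheta+2k\alpha),\qquad R(s)^2=\rho^2+\rho'^2+2\rho\rho'\cosh s .
\]

We need the diffracted wave in a form that is easy to compose. For $G$ smooth near the origin of $\R^2$, define a kernel on $\R\times\R^2\times\R^2$ by
\[
K[G](t,z,z')=\frac i{8\pi^3}\iiint e^{i\lambda(z\cdot e(\phi)+z'\cdot e(\phi')-t)}\,G(\phi,\phi')\,\psi(\phi,\phi')\,\chi(\lambda)\lambda\,d\lambda\,d\phi\,d\phi' .
\]
Here $\chi$ is smooth, vanishes for $\lambda\le1$, and equals $1$ for $\lambda\ge2$.

\begin{proposition}\label{prop:plane}
Take two rays of $C$ whose angular difference $\vartheta_0$ is not a pole of $S_\alpha$. Near each, use oriented Cartesian coordinates in which it is the positive $x$-axis. For $z$ near a point of the first ray, $z'$ near a point of the second, and $t$ near $\rho+\rho'$, the kernel of $e^{-it\sqrt{\Delta_C}}$ equals
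\[
K\big[S_\alpha(\vartheta_0+\phi-\phi')\big]
\]
modulo a smooth function.
\end{proposition}

\begin{proof}
The finite sum in \eqref{eq:SC} contributes no singularity here, because $d_k<\rho+\rho'$. Apply stationary phase in $s$ to \eqref{eq:SC}, and in $(\phi,\phi')$ to $K$. Each of the two kernels takes the form
\[
\int e^{i\lambda(\rho+\rho'-t)}a(z,z',\lambda)\chi(\lambda)\,d\lambda,\qquad a\sim\sum_{j\ge0}a_j(z,z')\lambda^{-j},\qquad a_0=\frac{S_\alpha(\vartheta)}{4\pi^2\sqrt{\rho\rho'}} .
\]
For the cone this is the expansion of Cheeger and Taylor \cite{CT}, with the principal amplitude given in \cite[Corollary 2.3]{FW}. By scaling, $a_j$ is in both cases homogeneous of degree $-1-j$ in $(\rho,\rho')$.

Let $b\lambda^{-j}$ be the first nonzero term in the difference of the two amplitudes, if there is one. Both kernels solve the wave equation in $z$ and in $z'$. Hence $b$ satisfies the transport equations
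\[
(2\del_\rho+\rho^{-1})b=(2\del_{\rho'}+\rho'^{-1})b=0,
\]
and so is homogeneous of degree $-1$. This forces $j=0$, whereas the leading terms agree.
\end{proof}

\section{Localization of the trace}\label{sec:loc}

Let $X$ be the double of $P$, a flat surface with a cone point over each vertex. Write $X^\circ$ for the complement of the cone points and $\sigma$ for the involution exchanging the two faces. The Dirichlet Laplacian on $P$ is the restriction of the Friedrichs Laplacian on $X$ to odd functions. Thus its half-wave kernel is
\[
\bU(t,z,z')=\bU_X(t,z,z')-\bU_X(t,z,\sigma z').
\]

We use the theorem on propagation of singularities \cite{CT,MW,Hil} in the following form. Over $X^\circ\times X^\circ$, the wavefront relation of $\bU_X(t)$ relates two covectors only if they have the same nonzero length and are joined by a geodesic of length $t$. The geodesic may change direction arbitrarily at cone points. Microlocally along such a geodesic, $\bU_X$ is the composition of the propagators of the planes and infinite cones that it visits. The latter statement follows from the former and finite propagation speed, on inserting microlocal cutoffs between successive cone points; see \cite{Hil} and \cite[\S4]{FW}.

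In \cite{Wun,Hil,FW}, cyclicity of the trace is used to remove cutoffs at the cone points. We use a version of this device based on Rellich's commutator with the radial field. It is an exact identity, which is convenient when all orders are needed.

\begin{lemma}\label{lem:comm}
Let $\V$ be a smooth $\sigma$-invariant vector field on $X^\circ$ which equals $\rho\del_\rho$ near each cone point. Then
\[
Q=\Delta-\tfrac12[\Delta,\V]
\]
is a differential operator with compact support in $X^\circ$, and
\begin{equation}\label{eq:T}
T(t):=\sum_j\lambda_j^2e^{-it\lambda_j}=\int_PQ_z\bU(t,z,z')\big|_{z'=z}\,dz .
\end{equation}
\end{lemma}

\begin{proof}
Since $[\Delta,\rho\del_\rho]=2\Delta$, the operator $Q$ vanishes near the cone points. Let $u$ be an odd eigenfunction on $X$ with eigenvalue $\lambda^2$. Then $[\Delta,\V]u=(\Delta-\lambda^2)\V u$. At a vertex of angle $\alpha$, the Bessel expansion of $u$ shows that $(\rho\del_\rho)^ku=O(\rho^{\pi/\alpha})$ for all $k$. Green's formula on the complement of small discs around the cone points therefore gives $\langle[\Delta,\V]u,u\rangle=0$. Thus $\langle Qu,u\rangle=\lambda^2\|u\|^2$, and we sum over an eigenbasis.
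\end{proof}

Restricting a kernel to the diagonal and integrating produces singularities only from the part of its wavefront set that is conormal to the diagonal. For $\bU$, such points come from closed trajectories in $\overline P$. Lemma~\ref{lem:closed} thus yields the following.

\begin{proposition}\label{prop:loc}
The distribution $T$ is smooth on $(0,2r)$. Modulo a function smooth near $t=2r$, the integral \eqref{eq:T} depends only on the microlocal germs of $\bU(2r)$ at those pairs of equal covectors which are tangent to a shortest crossing.
\end{proposition}

We now choose $\V$. Consider the finitely many crossings of types (S), (H) and (B). Let $N$ be the finite set consisting of their endpoints, their mutual intersections, and the vertices of $P$. Near each point of $N$, let $\V$ be the radial field centered at that point.

Given one of these crossings, choose coordinates in which it is $[0,r]\times\{0\}$. Take a smooth function $h$ which is identically $x_0$ near $x_0$ whenever $x_0\in[0,r]$ and $(x_0,0)\in N$. Near the crossing put
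\[
\V=(x-h(x))\del_x+y\del_y .
\]
On thin enough neighborhoods these definitions agree, and they lift smoothly to $X^\circ$. Extend them by a cutoff and average over $\sigma$. Near each of the crossings we then have
\begin{equation}\label{eq:Q}
Q=-h'(x)\del_x^2-\tfrac12h''(x)\del_x,\qquad\supp h'\subset(0,r),\qquad\int h'\,dx=r .
\end{equation}

\section{The first singularity of the wave trace}\label{sec:trace}

Let $\varrho\in C_c^\infty(\R)$ equal $1$ near $2r$ and have sufficiently small support, and set
\[
I(\lambda)=\int e^{i\lambda t}\varrho(t)\,T(t)\,dt .
\]
Using the notation of Lemma~\ref{lem:cross} for each shortest crossing, define
\begin{align}
G_H(\phi)&=\sum_{\text{type (H)}}m(\theta)\,\big[g_\alpha(\phi)-g_\alpha(\theta)\big],\label{eq:GH}\\
G_S(u,v)&=\sum_{\text{type (S)}}\big[g_\alpha(u)-g_\alpha(v)\big]\big[g_\omega(u)-g_\omega(v)\big].\label{eq:GS}
\end{align}
Here $m(\theta)=1$ for $\theta>0$ and $m(0)=1/2$. The numbers $g_\alpha(\theta)$ are finite by \eqref{eq:theta} and Lemma~\ref{lem:g}(a).

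\begin{theorem}\label{thm:trace}
If $P$ has no band, then
\begin{multline}\label{eq:trace}
I(\lambda)\equiv-\frac{ir\lambda^2}\pi\int e^{2i\lambda r\cos\phi}\,G_H(\phi)\cos\phi\;\psi\,d\phi\\
-\frac{r\lambda^2}{4\pi^2}\iint e^{2i\lambda r\cos u\cos v}\,G_S(u,v)\cos u\cos v\;\psi\,du\,dv .
\end{multline}
If $P$ has bands, of total width $W>0$, then
\begin{equation}\label{eq:band}
I(\lambda)=(r/\pi)^{1/2}\,W\,e^{2i\lambda r-i\pi/4}\,\lambda^{5/2}+o(\lambda^{5/2}).
\end{equation}
\end{theorem}

Apart from the factor $e^{2i\lambda r}$, the first term of \eqref{eq:trace} has an expansion in the powers $\lambda^{3/2-j}$ and the second in the powers $\lambda^{1-j}$, where $j=0,1,\dots$. Hence $I$ determines each of the two terms separately, modulo $O(\lambda^{-\infty})$.

\section{Proof of Theorem \ref{thm:trace}}\label{sec:traceproof}

By Proposition~\ref{prop:loc} we may treat each oriented shortest crossing separately. For each, we replace $\bU$ by a model kernel which has the same microlocal germ along it, and which has no further wavefront set conormal to the diagonal at $t=2r$. The results are then added.

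\subsection{Traces of plane wave kernels}
For types (H) and (S) the models will have the form
\begin{equation}\label{eq:model}
\frac1{4\pi^2}\iiint e^{\pm i\lambda(z\cdot e(\phi)-z'\cdot e(\phi'))-it\lambda}\,M(\lambda,\phi,\phi')\,\chi(\lambda)\lambda\,d\lambda\,d\phi\,d\phi',
\end{equation}
with $M$ supported near $\phi=\phi'=0$. The function $M$ oscillates with one of the phases $2r\cos\phi$, $2r\cos\phi'$ or $r(\cos\phi+\cos\phi'')$, where in the last case $\phi''$ is integrated out.

We must apply \eqref{eq:Q}, set $z'=z$, and integrate over a thin strip around the crossing. On the diagonal, stationarity of the total phase in $y$ gives $\phi=\phi'$. The sum of the derivatives in $\phi$ and $\phi'$ then gives $\phi=0$, and the derivative in $\phi$ gives $y=0$. For large $|y|$ this last derivative has size at least $c|y|$. We may therefore extend the integral to all $y\in\R$, with a smooth error.

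The integral in $y$ now produces $2\pi(\lambda\cos\phi)^{-1}\delta(\phi-\phi')$. By \eqref{eq:Q}, the integral in $x$ of the symbol of $Q$ is $r\lambda^2\cos^2\phi$. So \eqref{eq:model} contributes
\begin{equation}\label{eq:flux}
r\lambda^2\int M(\lambda,\phi,\phi)\cos\phi\,d\phi
\end{equation}
to $I(\lambda)$, modulo $O(\lambda^{-\infty})$. If the crossing is a side of $P$, only half of the strip lies in $P$. The integrand is then even in $y$, and \eqref{eq:flux} must be halved.

\subsection{Crossings of type (H)}
Put the vertex of angle $\alpha$ at the origin and the side $b$ at polar angle $-\theta$. The angles $0$ and $2\theta$ are not poles of $S_\alpha$. By Proposition~\ref{prop:plane}, the Dirichlet propagator for a passage through the vertex, arriving and leaving along the crossing, is microlocally $K[D]$, where
\begin{equation}\label{eq:D}
D(\phi,\phi')=S_\alpha(\phi-\phi')-S_\alpha(2\theta+\phi+\phi').
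\end{equation}

At the other end the crossing meets the side $\{x=r\}$ perpendicularly. Passage through this end is free propagation followed by $u\mapsto-u\circ\mu$, where $\mu(x,y)=(2r-x,y)$. This remains true when $\theta=0$, by the method of images in a right angle. Since $K[D]$ solves the free half-wave equation in each variable, the models for the two orientations are
\[
-K[D](t,\mu z,z')\qquad\text{and}\qquad-K[D](t,z,\mu z').
\]
Because $\mu z\cdot e(\phi)=2r\cos\phi-z\cdot e(-\phi)$, each has the form \eqref{eq:model}, with
\[
M(\lambda,\phi,\phi)=-\frac i{2\pi}\,e^{2i\lambda r\cos\phi}\,D(\phi,-\phi)\,\psi,\qquad D(\phi,-\phi)=g_\alpha(\phi)-g_\alpha(\theta).
\]
Substitution in \eqref{eq:flux} gives the first term of \eqref{eq:trace}.

\subsection{Crossings of type (S)}
Put the vertex of angle $\alpha$ at the origin and the vertex of angle $\omega$ at $(r,0)$. Let $D_\alpha$ be the function \eqref{eq:D} with $\theta=0$, and define $D_\omega$ likewise. Consider the orientation that reaches the origin first.

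The first passage is described by $K[D_\alpha]$. The second is described by $K[S_\omega(\phi-\phi')]$ in the coordinates $(r,0)-z$. The only ray leaving the origin and aimed at $(r,0)$ is the crossing itself, so the microlocal cutoff between these factors can be dropped. By Plancherel's theorem their composition is \eqref{eq:model}, with the lower sign and
\[
M(\lambda,\phi,\phi')=-\frac1{4\pi^2}\int e^{i\lambda r(\cos\phi+\cos\phi'')}\,S_\omega(\phi-\phi'')\,D_\alpha(\phi'',\phi')\,\psi\,d\phi'' .
\]
As $D_\alpha(\phi'',\phi)$ is odd in $\phi$, we may replace $S_\omega(\phi-\phi'')$ in \eqref{eq:flux} by its odd part $\frac12D_\omega(\phi,\phi'')$. The other orientation exchanges $\alpha$ and $\omega$. Halving, adding the two orientations and symmetrizing, we obtain
\[
-\frac{r\lambda^2}{16\pi^2}\iint e^{i\lambda r(\cos\phi+\cos\phi'')}\,(D_\alpha D_\omega)(\phi,\phi'')\,(\cos\phi+\cos\phi'')\,\psi\,d\phi\,d\phi'' .
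\]
The substitution $\phi=u+v$, $\phi''=u-v$ turns this into the second term of \eqref{eq:trace}.

\subsection{Bands}
The contributions computed so far are $O(\lambda^{3/2})$. To prove \eqref{eq:band} it therefore suffices to consider a single band $[0,r]\times[0,W]$.

Let $F_\lambda(|z-z'|)$ be the kernel on $\R^2$ of $2\int e^{i\lambda t}\varrho(t)\cos(t\sqrt\Delta)\,dt$. Replacing the half-wave group by $2\cos(t\sqrt\Delta)$ in this integral makes only an $O(\lambda^{-\infty})$ change. The function $F_\lambda$ has bounded support, uniformly in $\lambda$, and is rapidly decreasing off $\supp\varrho$. It has the expansion
\begin{equation}\label{eq:F}
F_\lambda(R)=\Big(\frac\lambda{2\pi R}\Big)^{1/2}e^{i\lambda R-i\pi/4}\big(\varrho(R)+O(\lambda^{-1})\big),
\end{equation}
which may be differentiated in $R$.

Inside the band the two orientations give the kernels $F_\lambda(|z-z'\pm(2r,0)|)$. The principal symbol of $Q$ at $(\pm\lambda,0)$ is $\lambda^2(1-\del_x\V^x)$, where $\V^x$ is the $x$-component of $\V$. Since $\V$ is tangent to the sides, the integral of this symbol over $0\le x\le r$ is $r\lambda^2$. These two kernels, cut off sharply at the edges of the band, thus give the main term of \eqref{eq:band}. We must show that the corrections at the edges are $o(\lambda^{5/2})$.

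Consider the edge $y=0$, near which $Q$ is given by \eqref{eq:Q}. If $\alpha=\omega=\pi/2$, the correction consists of the additional image in the line $y=0$. It contributes $O(\lambda^2)$, by stationary phase in $y$.

Otherwise put the obtuse vertex at the origin, so that one of the parallel sides lies along the positive $y$-axis. The models are the Dirichlet kernel of the infinite wedge, evaluated at $(\mu z,z')$ and at $(z,\mu z')$ and multiplied by $-1$. We discuss the first; the second is handled in the same way. The wedge kernel is the difference of two kernels \eqref{eq:SC}, one with $\vartheta$ near $0$ and one with
\[
\vartheta=\pi-\varepsilon,\qquad\varepsilon=\arg(\mu z)+\arg z' .
\]
As $Q$ involves only $\del_x$, we may set $y'=y\ne0$ before applying it. Then $\varepsilon$ has the sign of $y$, and $\del_x^j\varepsilon=O(|\varepsilon|)$ for every $j$.

In the finite sums, the term $k=0$ with $\vartheta=\pi-\varepsilon$ is present exactly when $y>0$. It is the kernel already counted. The other terms have $d_k\notin\supp\varrho$ and are negligible. The integral with $\vartheta$ near $0$ is $O(\lambda^2)$ after application of $Q$, by stationary phase in $s$.

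In the remaining integral, $s$ ranges over a bounded set and $R(s)$ is even. So we may replace $S_\alpha(\pi-\varepsilon+is)$ by its even part in $s$, which is
\[
-\frac\varepsilon{\varepsilon^2+s^2}+\text{a smooth function of }(\varepsilon,s).
\]
This function and its first two $x$-derivatives are bounded in $L^1(ds)$, uniformly in $y$. After application of $Q$, the integral is therefore $O(\lambda^{5/2})$ uniformly, by \eqref{eq:F}. For each fixed $y\ne0$ it is $O(\lambda^2)$, by stationary phase. By dominated convergence its integral in $z$ is $o(\lambda^{5/2})$. This proves Theorem~\ref{thm:trace}. \qed

\section{Recovering the angles}\label{sec:angles}

In this section $P$ has no band. We show how the two terms of \eqref{eq:trace} encode the geometry.

\begin{proposition}\label{prop:H}
Together with $r$, the first term of \eqref{eq:trace} determines
\begin{equation}\label{eq:Hdata}
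\sum_{\textup{type (H)}}m(\theta)\,\delta_\alpha\qquad\text{and}\qquad\sum_{\textup{type (H)}}m(\theta)\,g_\alpha(\theta),
\end{equation}
where $\delta_\alpha$ is the unit mass at $\alpha$. In particular, this term is $O(\lambda^{-\infty})$ only if there is no crossing of type \textup{(H)}.
\end{proposition}

\begin{proof}
In the variable $\sin(\phi/2)$ the phase is exactly quadratic. The coefficients of the expansion are then nonzero multiples of the even Taylor coefficients of the amplitude. Since $G_H$ is even and meromorphic, they determine $G_H$. Now apply Lemma~\ref{lem:g}(c) to \eqref{eq:GH}.
\end{proof}

The second term determines only an average of $G_S$. We find the angles from the first singularity in the analytic continuation of that average.

\begin{proposition}\label{prop:S}
If there is a crossing of type \textup{(S)}, the second term of \eqref{eq:trace} is not $O(\lambda^{-\infty})$. Together with $r$, it determines the pair of angles $(\alpha,\omega)$ of one such crossing.
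\end{proposition}

\begin{proof}
Let $\omega_0$ be the smallest angle at an endpoint of a crossing of type (S). Then $\pi/2<\omega_0<\pi$. Put $u_0=\omega_0-\pi/2$ and $\xi_0=\cos u_0\in(0,1)$. By Lemma~\ref{lem:g}(a), $G_S$ is analytic for $|u|,|v|<u_0$.

On the square $|u|,|v|<\pi/2$ consider the function $\xi=\cos u\cos v$. For $\xi_0<\xi\le1$, let $\Phi(\xi)\,d\xi$ be the pushforward of $G_S\,du\,dv$ under this function. The level curves in this range are compact and lie in $|u|,|v|<u_0$, so $\Phi$ is real analytic on $(\xi_0,1)$. By the analytic Morse lemma it is also analytic at $\xi=1$. Modulo $O(\lambda^{-\infty})$, the double integral in \eqref{eq:trace} equals
\[
\int_{\xi\le1}e^{2i\lambda r\xi}\,\xi\,\Phi(\xi)\,\psi(1-\xi)\,d\xi .
\]
Its expansion determines the Taylor series of $\Phi$ at $1$, and hence every analytic continuation of $\Phi$ along the real axis.

We now let $\xi\downarrow\xi_0$. The limiting level curve meets the poles of $G_S$ only at the four points $(\pm u_0,0)$ and $(0,\pm u_0)$. These contribute equally, by symmetry. Near $(u_0,0)$ we use the coordinates $(\xi,v)$, in which $du\,dv=d\xi\,dv/(\sin u\cos v)$ and the line $u=u_0$ becomes $\xi=\xi_0\cos v$. The pole has order at most two, so
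\begin{equation}\label{eq:Phi}
\Phi(\xi)=4\int\left[\frac{b_2(v)}{(\xi-\xi_0\cos v)^2}+\frac{b_1(v)}{\xi-\xi_0\cos v}\right]\psi(v)\,dv+\Phi_0(\xi).
\end{equation}
Here $b_1$ and $b_2$ are even and analytic, and $\Phi_0$ is smooth up to $\xi_0$. By Lemma~\ref{lem:g}(a), the polar part of $g_{\omega_0}(u)$ in these coordinates is
\[
\frac{\sin u_0\cos v}{2(\xi-\xi_0\cos v)} .
\]

Suppose first that some crossing of type (S) has both angles equal to $\omega_0$. Then $b_2(0)>0$, and \eqref{eq:Phi} gives $\Phi(\xi)\sim c(\xi-\xi_0)^{-3/2}$ with $c>0$.

Otherwise $b_2=0$ and
\[
b_1(v)=\frac12\sum\big[g_\alpha(u_0)-g_\alpha(v)\big],
\]
where the sum runs over the crossings of type (S) with $\omega=\omega_0$. Introduce the odd analytic coordinate $\tau$ with $\tau^2=\xi_0(1-\cos v)$, and write $b_1\,dv=\sum_jc_j\tau^{2j}\,d\tau$. For $\epsilon>0$,
\[
\int\frac{\tau^{2j}\psi(\tau)}{\epsilon+\tau^2}\,d\tau=\pi(-1)^j\epsilon^{j-1/2}+\text{a function smooth up to }\epsilon=0 .
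\]
Thus the half-integer powers in the asymptotic expansion of $\Phi$ at $\xi_0$ are
\[
4\pi\sum_{j\ge0}(-1)^jc_j(\xi-\xi_0)^{j-1/2}.
\]
They determine $b_1$. By Lemma~\ref{lem:g}(c), $b_1$ is not identically zero, and it determines the angles $\alpha$ in the sum.

In both cases $\Phi$ fails to be smooth up to $\xi_0$. In particular, its Taylor series at $1$ is not zero. Moreover $\xi_0$ is the point at which the continuation of that series to the left first fails, so $\omega_0$ is determined. The growth of $\Phi$ at $\xi_0$ tells us which case occurs, and in each case we have found an angle paired with $\omega_0$.
\end{proof}

\section{The fourth side}\label{sec:fourth}

The proof of the next result uses polarization, or two-point rearrangement; see \cite{BS} for this technique and its applications to eigenvalues.

\begin{proposition}\label{prop:fourth}
Let $P$ and $P'$ be quadrilaterals with the same area, the same value of $\Sigma$, and the same first eigenvalue. Suppose that each has a side of length $\ell$ with end angles $\alpha\ge\omega$, where $\alpha+\omega\ge\pi$. Then $P$ and $P'$ are congruent.
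\end{proposition}

\begin{proof}
Place the quadrilaterals as $P=ABCD$ and $P'=A'BCD'$, with the angle $\alpha$ at $B$ and $\omega$ at $C$. We arrange that $A,A'$ lie on one ray from $B$, and $D,D'$ on one ray from $C$. The two remaining angles have the same sum, and the same sum of reciprocals, in $P$ as in $P'$. Hence $\{A,D\}=\{A',D'\}$ as pairs of angles. There are three configurations.
\begin{enumerate}[(a)]
\item If $\alpha<\pi$ and $\alpha+\omega>\pi$, the lines $AB$ and $DC$ meet at a point $E$ beyond the side $BC$. Let $Z$ and $Z'$ be the open triangles $EAD$ and $EA'D'$. Then $P=Z\cap Y$ and $P'=Z'\cap Y$, where $Y$ is an open half-plane bounded by the line $BC$.
\item If $\alpha+\omega=\pi$, the same holds with $Z$ and $Z'$ half-strips ending at $AD$ and $A'D'$.
\item If $\alpha>\pi$, the line $AB$ meets the sides $CD$ and $CD'$ at a point $E$. Define $Z$ and $Z'$ as in (a). Then $P=Z\cup Y$ and $P'=Z'\cup Y$, where $Y$ is the open triangle $BCE$ together with the open segment $BE$.
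\end{enumerate}
Let $\tau$ be the reflection in the bisector of the angle of $Z$ at $E$, or in case (b) in the midline of the strip. The equality of angles and of areas shows that $Z'=Z$ or $Z'=\tau Z$. In the first case $P=P'$, so assume the second.

Let $H$ be a closed half-plane bounded by the axis of $\tau$. Say that a set $\Omega$ \emph{leans toward $H$} if $z\in H$ and $\tau z\in\Omega$ imply $z\in\Omega$. Every half-plane leans toward one of the two choices of $H$. So does $Z$, which is the intersection of a half-plane with a $\tau$-invariant set. In case (c) the set $Y$ lies strictly on one side of the axis, and it is disjoint from $Z\cup\tau Z$.

Choose $H$ so that $Y$ leans toward it. Exchanging $P$ and $P'$ if necessary, we may assume that $Z$ does too. We claim that for $z\in H$,
\begin{equation}\label{eq:pol}
\begin{aligned}
z\in P'\ \text{ or }\ \tau z\in P'&\quad\Longrightarrow\quad z\in P,\\
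z\in P'\ \text{ and }\ \tau z\in P'&\quad\Longrightarrow\quad\tau z\in P .
\end{aligned}
\end{equation}
In cases (a) and (b), the first hypothesis implies that each of $Y$ and $Z$ contains one of $z,\tau z$, and hence contains $z$. The second implies that each contains both points. In case (c), the first hypothesis implies that $z\in Y$ or that $Z$ contains one of $z,\tau z$. Under the second, $\tau z\in\tau Z$, so $z\notin Y$; hence $z\in\tau Z$ and $\tau z\in Z$. This proves \eqref{eq:pol}.

Let $u$ be the positive first eigenfunction of $P'$, extended by zero. Define $u^*=\max(u,u\circ\tau)$ on $H$ and $u^*=\min(u,u\circ\tau)$ elsewhere. This operation only exchanges the values at some pairs $z,\tau z$. It gives a continuous function in $H^1(\R^2)$ with the same $L^2$ norm and Dirichlet integral as $u$. By \eqref{eq:pol}, $u^*\in H_0^1(P)$. Since the first eigenvalues agree, $u^*$ is a first eigenfunction of $P$, and so it is positive and real analytic there.

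The closed sets $\{u^*=u\}$ and $\{u^*=u\circ\tau\}$ cover $P$, so one of them has nonempty interior $O$ in $P$. Suppose it is the first. At a point $z\in\overline O\cap P$ we have $u(z)=u^*(z)>0$, so $z\in P'$. Both functions are then analytic near $z$, and they agree near $z$. Thus $O$ is closed in $P$, whence $O=P$ and $P\subset P'$. Equality of areas gives $P=P'$. In the other case the same argument gives $P=\tau P'$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Let $P$ and $P'$ be isospectral quadrilaterals. They share the invariants \eqref{eq:heat} and the distribution $T$. By Proposition~\ref{prop:loc}, $T$ is smooth on $(0,2r)$. By Theorem~\ref{thm:trace} and Propositions~\ref{prop:H} and~\ref{prop:S}, it is singular at $2r$. Hence $r(P)=r(P')$. Since \eqref{eq:trace} is $O(\lambda^{3/2})$, either both quadrilaterals have a band or neither does.

By Proposition~\ref{prop:fourth}, it suffices to find a side of $P$ and a side of $P'$ with equal lengths and equal end angles, whose sum is at least $\pi$. We call this a \emph{common side}.

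\subsection*{Case 1: there is a band}
Both quadrilaterals are trapezoids of height $r$. Let the legs of $P$ have end angles $(\pi-\omega_i,\omega_i)$, where $\omega_i\in(0,\pi/2]$ and $i=1,2$. Then
\[
\csc\omega_1+\csc\omega_2=\frac{|\del P|}r-\frac{2|P|}{r^2},\qquad\sum_{i=1}^2\frac\pi{\omega_i(\pi-\omega_i)}=\Sigma(P).
\]
By Lemma~\ref{lem:A1} these numbers determine $\{\omega_1,\omega_2\}$. The legs have lengths $r\csc\omega_i$, so either leg is a common side.

From now on there is no band.

\subsection*{Case 2: one of the quadrilaterals has a crossing of type (S)}
By Proposition~\ref{prop:S} both do, and they have a common side of length $r$.

In the remaining cases each quadrilateral has one or two shortest crossings, all of type (H). The data \eqref{eq:Hdata} agree for $P$ and $P'$.

\subsection*{Case 3: one of them, say $P$, has a single shortest crossing}
Let its parameters be $(\alpha,\theta)$, and recall from \eqref{eq:theta} that $\theta<\alpha/2$. Suppose $P'$ had two crossings. Comparing the measures in \eqref{eq:Hdata}, both would have parameters $(\alpha,0)$, while $\theta>0$. The second invariant would give $g_\alpha(\theta)=g_\alpha(0)$, contrary to Lemma~\ref{lem:g}(b).

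So $P'$ has one crossing. It has the same $\alpha$ and the same weight $m$, and hence the same $\theta$, again by Lemma~\ref{lem:g}(b). The side $b$, of length $r/\cos\theta$, is a common side.

\subsection*{Case 4: both have two shortest crossings}
Label $P=ABCD$ so that the crossings belong to the sides $AB$ and $BC$, and label $P'$ likewise. Then $A+B>\pi$ and $B+C>\pi$. There are two possibilities.
\begin{enumerate}[(i)]
\item $B\le\pi/2$, and the crossings start at $A$ and at $C$.
\item $B>\pi/2$, both crossings start at $B$, and $A,C\le\pi/2$.
\end{enumerate}

Suppose both quadrilaterals satisfy (i). By \eqref{eq:Hdata} we may assume $A=A'$ and $C=C'$. The angle sum and $\Sigma$ then give $\{B,D\}=\{B',D'\}$. Adding the two inequalities above shows that $B>D$, and likewise $B'>D'$. So $B=B'$, and $AB$, of length $r/\sin B$, is a common side.

Suppose both satisfy (ii). Then $B=B'$ by \eqref{eq:Hdata}. The crossings cut $P$ into two right triangles, possibly degenerate, and a kite with two right angles. Hence $D<\pi$ and
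\[
\frac{2|P|}{r^2}=\cot A+\cot C+2\cot\frac D2,\qquad\frac{|\del P|}r-\frac{2|P|}{r^2}=\csc A+\csc C .
\]
Lemma~\ref{lem:A2} gives $\{A,C\}=\{A',C'\}$. So $AB$, of length $r/\sin A$, is a common side.

Finally, suppose that $P$ satisfies (i) and $P'$ satisfies (ii). By \eqref{eq:Hdata}, $A=C=B'$; call this angle $\alpha$. In $P$ we have $\pi-\alpha<B\le\pi/2$ and $D=2\pi-2\alpha-B$, so
\[
D<\pi-\alpha<B<\alpha .
\]
In $P'$ we have $\pi-\alpha<A',C'\le\pi/2$, and therefore
\[
\pi-\alpha\le D'=2\pi-\alpha-A'-C'<\alpha .
\]
The triple $(A',C',D')$ thus lies in the open interval $(D,\alpha)$, and it has the same sum as $(D,B,\alpha)$. It is consequently majorized by the latter triple and is not a permutation of it. Strict convexity of $1/x$ gives $\Sigma(P')<\Sigma(P)$, so this combination does not occur.

In every case that can occur, $P$ and $P'$ have a common side. They are therefore congruent. \qed

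\appendix
\section{Two elementary lemmas}\label{app}

The first lemma is a fact of the kind used for trapezoids in \cite{HLR1}. We include a short proof.

\begin{lemma}\label{lem:A1}
An unordered pair $\omega_1,\omega_2\in(0,\pi/2]$ is determined by the two numbers $\sum_i\csc\omega_i$ and $\sum_i[\omega_i(\pi-\omega_i)]^{-1}$.
\end{lemma}

\begin{proof}
The quantity $q=[\omega(\pi-\omega)]^{-1}$ is a coordinate on $(0,\pi/2]$, and $c=\pi^2q\ge4$. It suffices to show that $\csc\omega$ is a strictly convex function of $q$. Put $n_k=k(k+1)$. Pairing terms in the partial fraction expansion of the cosecant gives
\[
\csc\omega=\sum_{k\ge0}(-1)^k\frac{(2k+1)\pi q}{1+n_k\pi^2q},\qquad\frac{d^2\csc\omega}{dq^2}=2\pi^3\sum_{k\ge1}(-1)^{k+1}\frac{n_k\sqrt{4n_k+1}}{(1+cn_k)^3}.
\]
For $n\ge2$, the logarithmic derivative of $n\sqrt{4n+1}\,(1+cn)^{-3}$ is less than $\frac3{2n}-\frac3{n+1/4}$, which is negative. The last series is thus alternating, with decreasing terms and a positive first term. Its sum is positive.
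\end{proof}

\begin{lemma}\label{lem:A2}
Fix $B$. Among pairs $0<A\le C\le\pi/2$ for which $D=2\pi-B-A-C$ lies in $(0,\pi)$, the pair $(A,C)$ is determined by
\[
\csc A+\csc C\qquad\text{and}\qquad J=\cot A+\cot C+2\cot(D/2).
\]
\end{lemma}

\begin{proof}
Parametrize a level curve of $\csc A+\csc C$ by $s=\csc A$. Where $A<C<\pi/2$ we have
\[
\frac{dA}{ds}=-\frac{\sin^2A}{\cos A},\qquad\frac{dC}{ds}=\frac{\sin^2C}{\cos C}.
\]
So $A+C$ increases along the curve, and the condition $0<D<\pi$ singles out an interval of values of $s$. With $k=\csc^2(D/2)>1$, we find on that interval
\[
\frac{dJ}{ds}=f(A)-f(C),\qquad f(x)=(1-k)\sec x+k\cos x .
\]
For each $k>1$ the function $f$ is strictly decreasing on $(0,\pi/2)$. Hence $J$ is strictly increasing along the curve.
\end{proof}

\end{document}
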